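\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Iterated logarithms for singular K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the leading order behavior of a singular K\"ahler-Einstein metric, arising as a non-collapsed limit, at any point where the tangent cone has a smooth cross section. No stability hypothesis is made on the germ. In suitable holomorphic coordinates the ball of radius $r$ is comparable to a polydisc with radii of the form $r^d|\log r|^{a_1}(\log|\log r|)^{a_2}\cdots$, and the exponents are computed from the germ by invariant theory. This makes the second step of the Donaldson-Sun degeneration canonical. We deduce that in a degenerating family the minimal bubble at such a point is unique as a variety, and we compute it and its scale from the germ of the family. For these cones this gives the algebraic description of minimal bubbles predicted by Sun and de Borbon-Spotti.
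\end{abstract}

\maketitle

\section{Introduction}

Singular K\"ahler-Einstein metrics arise as limits of smooth ones, and a basic problem is to describe them near their singular points. Let $(Z,p)$ be the pointed Gromov-Hausdorff limit of a non-collapsed sequence of complete K\"ahler-Einstein manifolds of complex dimension $n$, with Einstein constants in $[-1,1]$, and write $\omega$ for the limit metric. In the polarized case Donaldson-Sun~\cite{DS17} showed that the tangent cone $\Ca$ at $p$ is unique, and is reached from the germ $(Z,p)$ in two steps. The order of vanishing of holomorphic functions is a valuation, whose graded ring defines a K-semistable Fano cone $W$, and $W$ in turn degenerates to $\Ca$. When a tangent cone has a smooth cross section, Zhang~\cite{Zh} showed that no polarization is needed. By Li-Xu~\cite{LX} and Li-Wang-Xu~\cite{LWX}, the valuation and the two cones depend only on the germ. The degeneration of $W$ to $\Ca$, however, involves a choice.

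How well the cone describes the metric is a further question. Hein-Sun~\cite{HS} and Chiu-Sz\'ekelyhidi~\cite{CSz} proved polynomial convergence when the germ is isomorphic to $\Ca$, and \cite{CSz} also treats a family of unstable hypersurface singularities by comparison with a model metric. For smooth cross sections, Zhang~\cite{Zh} proved that the convergence is polynomial exactly when $W\cong\Ca$. When $W\not\cong\Ca$ there is the logarithmic bound of Colding-Minicozzi~\cite{CM} for the rate, but the theory of \cite{DS17} determines the shape of $B(p,r)$ only up to factors $r^{o(1)}$.

Our main result determines these factors. Write $\ell_1(r)=|\log r|$ and $\ell_{\nu+1}=\log\ell_\nu$, and write $A\asymp B$ if $A/B$ is bounded above and below by positive constants. We assume throughout that $n\geq3$, since in dimension two the singularities are quotients.

\begin{thm}\label{thm:main}
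Suppose that a tangent cone $\Ca$ at $p$ has a smooth cross section. There are a holomorphic embedding $y:(Z,p)\to(\CC^N,0)$, an embedding $\Ca\subset\CC^N$, and functions
\[ \lambda_j(r)=r^{d_j}\,\ell_1(r)^{a_{j1}}\cdots\ell_q(r)^{a_{jq}},\qquad 1\leq j\leq N, \]
all constructed from the germ $(Z,p)$ without reference to $\omega$, such that the following hold as $r\to0$.
\begin{enumerate}
\item There are linear automorphisms $b_r$ of $\Ca$, lying in a fixed compact set, such that the maps $b_r\big(y_1/\lambda_1(r),\ldots,y_N/\lambda_N(r)\big)$ on $(Z,r^{-2}\omega,p)$ converge to the embedding of the tangent cone. In particular, on $B(p,r)\setminus B(p,r/2)$,
\[ \omega\asymp r^2\sum_j\lambda_j(r)^{-2}\sqrt{-1}\,dy_j\wedge d\bar y_j. \]
\item For each non-zero $f\in\mathcal{O}_{Z,p}$ there are $d,a_1,\ldots,a_q$ with
\[ \sup_{B(p,r)}|f|\asymp r^d\,\ell_1(r)^{a_1}\cdots\ell_q(r)^{a_q}. \]
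The map $f\mapsto(d,-a_1,\ldots,-a_q)$ is a valuation for the lexicographic order. It depends only on the germ, and its graded ring is the coordinate ring of $\Ca$.
\end{enumerate}
We have $q=0$ if and only if $W\cong\Ca$.
\end{thm}

The exponents are given by a finite algorithm. In Section~\ref{sec:example} we carry it out for a six dimensional germ, where it gives a function of size $r^6|\log r|^{-1}(\log|\log r|)^{-1}$.

The logarithmic factors also govern how singularities form. Let $\mathcal{X}\to\Delta$ be a flat projective $\mathbf{Q}$-Gorenstein family of normal varieties $X_t$ over the disc, with K\"ahler-Einstein metrics $\omega_t$. We assume that the $(X_t,\omega_t)$ are uniformly non-collapsed polarized manifolds, or limits of such, as in \cite{DS17}. We also assume that the $\omega_t$ have uniformly bounded local potentials, and converge smoothly to $\omega_0$ on the regular part of $X_0$. The standard example is a polarized smoothing of a Calabi-Yau variety with canonical singularities \cite{RZ,DS14}. Let $\sigma$ be a section such that $p=\sigma(0)$ is a singular point of $X_0$, while $\sigma(t)$ is a smooth point of $X_t$ for $t\neq0$. Following Sun~\cite{Sun}, a limit
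\begin{equation}\label{eq:bubble}
(Z',z')=\lim\,(X_{t_i},r_i^{-2}\omega_{t_i},\sigma(t_i)),\qquad t_i,r_i\to0,
\end{equation}
is a \emph{minimal bubble} if it is asymptotic to the tangent cone $\Ca$ at $p$, but is not a cone with vertex $z'$.

Sun proved that minimal bubbles exist along subsequences. He conjectured that they can be constructed algebraically in two steps, and de Borbon-Spotti~\cite{dBS} refined this prediction. Odaka~\cite{Od2} constructed candidates, with a non-canonical second step, and asked whether they agree with the metric bubbles. The comparison has been made in low dimensional examples and for nodes \cite{dBS,Od2}, and for K3 surfaces \cite{Ta}. Our second result is the following.

\begin{thm}\label{thm:main2}
Suppose that $\Ca$ has a smooth cross section. There are a pointed affine variety $(Y,0)$ and a function
\[ \varrho(t)=|t|^s\,\ell_1(|t|)^{\kappa_1}\cdots\ell_q(|t|)^{\kappa_q},\qquad s>0, \]
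computed by a finite algorithm from the germ of $(\mathcal{X},\sigma)$ at $p$, with the following property. A limit \eqref{eq:bubble} is a minimal bubble if and only if $r_i\asymp\varrho(t_i)$, and every minimal bubble is biholomorphic to $(Y,0)$.
\end{thm}

Thus the variety underlying the minimal bubble depends neither on the sequence $t_i$ nor on the global geometry of the family.

The main technical ingredient is a decay estimate which reduces the Einstein equation on a long neck to the gradient flow of a moment map on the deformation space of $\Ca$, with summable errors. As in \cite{CSz}, we compare the metric at each scale with the best member of a family of model metrics, but here the complex structure of the model varies as well. The models come from a finite dimensional reduction in the style of Sz\'ekelyhidi~\cite{Sz}, which Chen-Sun~\cite{ChS} applied to the Calabi flow. The comparison on annuli goes back to Simon~\cite{Si} and Cheeger-Tian~\cite{CT}. Iterated logarithms in moment map flows were discovered by Haiden-Katzarkov-Kontsevich-Pandit~\cite{HKKP} for quiver representations. Ib\'a\~nez N\'u\~nez~\cite{IN} defined the corresponding filtrations for general reductive groups, and conjectured that they describe the flow. We prove the case that we need, following the inductive method of \cite{HKKP}.

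The smoothness of the cross section is essential in our construction of the models, and we do not treat singular cross sections. We determine only the first bubble of a degeneration, and we do not address which germs with $W\not\cong\Ca$ are smoothable.

In Section~\ref{sec:flow} we study the moment map flow. We construct the model metrics in Section~\ref{sec:model}, and prove the decay estimate in Section~\ref{sec:decay}. Theorems~\ref{thm:main} and \ref{thm:main2} are proved in Sections~\ref{sec:semistable} and \ref{sec:bubble}. The letters $c,C$ denote positive constants that may change from line to line.

\section{The moment map flow}\label{sec:flow}

Let $G$ be a complex reductive group with maximal compact subgroup $K$, and let $\mathfrak{p}=\sqrt{-1}\mathfrak{k}$. Fix an invariant symmetric bilinear form on $\mathfrak{g}$ that is positive definite on $\mathfrak{p}$. An element of $\mathfrak{g}$ is \emph{real} if it is conjugate to an element of $\mathfrak{p}$. A vector $v$ in a representation $V$ is \emph{null} if $0\in\overline{Gv}$.

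To a null vector we attach commuting real elements $\eta_1,\ldots,\eta_q$. If $v=0$, then $q=0$. Otherwise we proceed as follows.
\begin{itemize}
\item[(a)] Among the real $\eta$ for which $v$ has only weights at least $1/2$, let $\eta_1$ have the least norm. Let $L$ be its centralizer, $V'$ its $1/2$-eigenspace, and $v'$ the component of $v$ in $V'$. Then $v'$ is semistable for the action of $L$ on $V'$, twisted by the character dual to $\eta_1$.
\item[(b)] In the semistable locus, the closure of $Lv'$ contains a unique closed orbit. There is a point $u$ in this orbit, with reductive stabilizer $G_1$, and a $G_1$-invariant complement $V_1$ of $\mathfrak{l}u$ in $V'$, such that $v'=u+v_1$ with $v_1\in V_1$ null for $G_1$.
\end{itemize}
We then repeat this with $(G_1,V_1,v_1)$. The process stops because $\eta_1\notin\mathfrak{g}_1$, so that $\dim G_1<\dim G$. Statement (a) is due to Kempf, Kirwan and Ness (see \cite{Ki}, and \cite{GRS} for forms that are not rational), and (b) is Luna's slice theorem~\cite{Lu}. If the character is irrational, then a nearby rational one has the same semistable locus, and we use that in (b). We set
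\[ \Lambda(\tau)=\tau^{-\eta_1}(\log\tau)^{-\eta_2}(\log\log\tau)^{-\eta_3}\cdots\in G. \]

Now choose a $K$-invariant Hermitian product on $V$. Define $\mu(v)\in\mathfrak{p}$ by $\langle\mu(v),\zeta\rangle=\langle\zeta v,v\rangle$, and consider the flow
\begin{equation}\label{eq:flow}
\dot\gamma\gamma^{-1}=-\mu(\gamma v).
\end{equation}
This is the downward gradient flow of the convex function $\frac12|gv|^2$ on the non-positively curved space $K\backslash G$, whose distance we denote by $\dist$. The flow therefore does not increase distances. In particular, a path that satisfies \eqref{eq:flow} up to an integrable error stays at bounded distance from every solution. A non-zero null vector is not a zero of $\mu$, so by compactness
\begin{equation}\label{eq:KN}
|\mu(v)|\geq c|v|^2\quad\text{for all null }v.
\end{equation}
Since $\frac{d}{d\tau}|\gamma v|^2=-2|\mu(\gamma v)|^2$, it follows that $|\gamma(\tau)v|\leq C\tau^{-1/2}$.

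\begin{prop}\label{prop:flow}
Let $v$ be null. For any choices in the construction of $\Lambda$, any invariant Hermitian product, and any solution of \eqref{eq:flow}, the path $\gamma(\tau)\Lambda(\tau)^{-1}$ stays in a compact subset of $G$ as $\tau\to\infty$. In particular $|\Lambda(\tau)v|\leq C\tau^{-1/2}$.
\end{prop}

\begin{proof}
We use induction on $\dim G$, the case $v=0$ being trivial. The statement is unchanged if we move $v$ and all the choices by an element of $G$, so we can assume that $\eta_1\in\mathfrak{p}$. By the Kempf-Ness theorem we can then move them by an element of $L$ so that $\mu(u)=\eta_1$. Note that $\mu$ maps $V'$ into $\mathfrak{l}$. Now $G_1$ is the complexification of $K\cap G_1$. We write $\mathfrak{p}_1=\mathfrak{p}\cap\mathfrak{g}_1$.

Let $\mathrm{pr}$ be the orthogonal projection of $V'$ onto $(\mathfrak{l}u)^\perp$. It is $G_1$-equivariant. We give $V_1$ the norm $|\mathrm{pr}\,x|$, and write $\mu_1$ for the resulting moment map of $G_1$. Let $h_1(s)$ solve the corresponding flow for $v_1$, and put $x=h_1(s)v_1$. Then $|x|\leq Cs^{-1/2}$ and $|\dot x|\leq C|x|^3$.

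Choose a linear map $\theta:V_1\to\mathfrak{l}$ with $x+\theta(x)u=\mathrm{pr}\,x$. Then $e^{\theta(x)}(u+x)=u+z$, where $z=\mathrm{pr}\,x+O(|x|^2)$. For $\zeta'\in\mathfrak{p}\cap\mathfrak{l}$ we have
\[ \langle\mu(u+z)-\eta_1,\zeta'\rangle=2\operatorname{Re}\langle\zeta'u,z\rangle+\langle\zeta'z,z\rangle. \]
So $\mu(u+z)-\eta_1=O(|x|^2)$, and its component in $\mathfrak{p}_1$ is $\mu_1(x)+O(|x|^3)$. The derivative of $\zeta\mapsto\mu(e^\zeta u)$ at zero is given by the form $2\operatorname{Re}\langle\zeta u,\zeta'u\rangle$ on $\mathfrak{p}\cap\mathfrak{l}$, whose kernel is $\mathfrak{p}_1$. We can therefore remove the remaining component, using some $\zeta(x)=O(|x|^2)$ that depends smoothly on $x$. The path $h=e^{\zeta(x)}e^{\theta(x)}h_1$ in $L$ then satisfies
\[ \mu(hv')-\eta_1=\mu_1(x)+O(|x|^3),\qquad \dot hh^{-1}=-\mu_1(x)+O(|x|^3). \]

Let $g(\tau)=\tau^{-\eta_1}h(\log\tau)$. By induction $h(s)$ grows at most polynomially in $s$, so $gv=\tau^{-1/2}(hv'+O(\tau^{-c}))$. It follows that
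\[ \dot gg^{-1}+\mu(gv)=\tau^{-1}\,O\big(\tau^{-c}+(\log\tau)^{-3/2}\big), \]
which is integrable. Hence $\dist(g,\gamma)$ is bounded. Since $\eta_1$ is central in $\mathfrak{l}$, the inductive hypothesis for $h_1$ shows that $g\Lambda^{-1}$ is bounded.
\end{proof}

\section{Model metrics}\label{sec:model}

Let $\Ca$ be a Calabi-Yau cone with smooth cross section $\Sigma$ and metric $\ddb(r^2/2)$. Its coordinate ring is graded by the rate of growth, $R(\Ca)=\bigoplus R_d$. We embed $\Ca\subset\CC^N$ using bases of all the $R_d$ with $0<d\leq D_0$, for a large $D_0$. The field $r\partial_r$ is then given by a matrix $\xi=\operatorname{diag}(d_1,\ldots,d_N)$. Let $\mathcal{G}$ be the centralizer of $\xi$ in $GL(N)$, let $G\subset\mathcal{G}$ be the stabilizer of $\Ca$, and let $K\subset G$ be the subgroup of isometries.

We recall some standard facts. The group $G$ is the complexification of $K$. The map $\zeta\mapsto h_\zeta=\zeta(r^2/2)$ identifies $\mathfrak{p}$ with $\mathbf{R}r^2\oplus H$, where $H$ is the space of Reeb invariant harmonic functions of degree two. Every harmonic function of degree two is the sum of an element of $H$ and a pluriharmonic function. For these see \cite[Theorem 2.14]{HS} and \cite{DS17}. Since $\Ca$ is Cohen-Macaulay and $n\geq3$, we have
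\begin{equation}\label{eq:H1}
H^1(\Ca\setminus\{0\},\mathcal{O})=0.
\end{equation}
On $\mathfrak{g}$ we use the algebraically defined quadratic form
\[ \langle\zeta,\zeta\rangle=\lim_{u\to0^+}u^{n+2}\tr\big(\zeta^2e^{-u\xi}\,\big|\,R(\Ca)\big). \]
It is a multiple of the Hessian of the volume function, and on $\mathfrak{p}$ it equals $c\int_\Sigma h_\zeta^2$ (see \cite{MSY,CoSz}).

Let $I$ be the ideal of $\Ca$, and let $\mathrm{Hilb}$ be the multigraded Hilbert scheme of cones in $\CC^N$ with the same Hilbert function. Choose $G$-invariant complements $I_d^c$ of the graded pieces $I_d$. For a large $D_1$, the cones near $\Ca$ have the form
\[ W_v=\{P+v(P)=0\text{ for all }P\in I_d,\ d\leq D_1\},\qquad v\in\bigoplus_{d\leq D_1}\operatorname{Hom}(I_d,I_d^c). \]
In this vector space let $V$ be a $G$-invariant complement of the tangent space of the orbit $\mathcal{G}[\Ca]$, and let $\mathcal{S}=\mathrm{Hilb}\cap V$. Every point of $\mathrm{Hilb}$ near $[\Ca]$ is moved into $\mathcal{S}$ by an element of $\mathcal{G}$ near the identity. Note that $\xi$ acts trivially on $V$.

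\begin{lemma}\label{lemma:slice}
Let $W$ be a K-semistable Fano cone degenerating to $\Ca$. Then $W\cong W_{v_0}$ for a null vector $v_0\in\mathcal{S}$. If $h\in\mathcal{G}$ and $hv_0$ is a sufficiently small element of $\mathcal{S}$, then $h\in G$.
\end{lemma}

\begin{proof}
Let $\mathcal{Y}$ be the K-semistable locus in the closure of $\mathcal{G}[W]$. By the uniqueness of K-polystable degenerations \cite{LWX}, all its points degenerate to $\Ca$. The stack of K-semistable Fano cones has a good moduli space \cite{Od1}, so the good moduli space of its closed substack $[\mathcal{Y}/\mathcal{G}]$ is a point. This means that $\mathcal{Y}$ is affine, and that $\mathcal{G}[\Ca]$ is its only closed orbit. By Luna's theorem, the null vectors in $\mathcal{S}\cap\mathcal{Y}$ form a neighborhood $\mathcal{N}$ of $0$ in $\mathcal{S}\cap\mathcal{Y}$, and $\mathcal{Y}=\mathcal{G}\times_G\mathcal{N}$. Both claims follow.
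\end{proof}

We now construct approximately scalar flat metrics on the $W_v$. They are not cones, and property (3) below says that rescaling them moves $v$ along the flow \eqref{eq:flow}.

\begin{prop}\label{prop:model}
There are a $K$-invariant Hermitian product on $V$, and functions $\Phi_v$ on $\CC^N\setminus\{0\}$ depending smoothly on small $v\in V$, with the following properties. The estimates hold with all derivatives on compact sets.
\begin{enumerate}
\item $\Phi_{kv}(ky)=\Phi_v(y)$ for $k\in K$. The function $\Phi_0$ is positive and homogeneous of degree two, and it restricts to $r^2/2$ on $\Ca$.
\item If $v\in\mathcal{S}$ is null, then the metric $\ddb\Phi_v$ on $W_v$ has scalar curvature $O(|v|^3)$.
\item With $g=e^{-\mu(v)}$ we have $e^{-2}\Phi_{gv}(ge^\xi y)=\Phi_v(y)+O(|v|^4)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\psi(y,v)$ be a smooth positive $K$-invariant function, homogeneous of degree two in $y$, such that $\psi(\cdot,0)$ extends $r^2/2$. For small $v\in\mathcal{S}$ it is the potential of a cone metric on $W_v$. Let $S_v$ be $\psi$ times the scalar curvature of this metric. Using an equivariant tubular projection onto $\Ca\setminus\{0\}$, we view $S_v$ as a Reeb invariant function on $\Sigma$. Locally $W_v$ is a graph, cut out by $N-n$ of its equations, and this graph is defined for all small $v\in V$. With a partition of unity and an average over $K$ we can therefore extend $S_v$, and the other local quantities below, smoothly and equivariantly to $v\in V$.

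At $v=0$, the linearization of $S_v$ under $\psi\mapsto\psi+r^2f$ is $-c\,\Delta_\Sigma(\Delta_\Sigma+4n)f$. On Reeb invariant functions its cokernel is $\{h_\zeta|_\Sigma:\zeta\in\mathfrak{p}\}$. We add to $\psi$ equivariant terms of order one and two in $v$, to arrange that
\begin{equation}\label{eq:Sv}
S_v=h_{\zeta(v)}|_\Sigma+O(|v|^3),\qquad\zeta(v)\in\mathfrak{p},\quad\zeta(0)=0.
\end{equation}

Next we identify $\zeta(v)$ when $v\in\mathcal{S}$ is null. The function $\varphi=\log\psi$ is a potential for the transverse K\"ahler metric of $W_v$. For $\zeta\in\mathfrak{p}$ consider the potentials $\varphi_s(y)=\varphi(e^{s\zeta}y,e^{s\zeta}v)$ on the fixed variety $W_v$. Define $\mathfrak{m}(v)\in\mathfrak{p}$ by
\[ \langle\mathfrak{m}(v),\zeta\rangle=-\int\dot\varphi_0\,S_v, \]
where we integrate over the cross section of $W_v$. Then $\mathfrak{m}(gv)$ is the gradient of the Mabuchi energy of $\varphi(gy,gv)$, viewed as a function on the part of $K\backslash G$ where $gv$ is small. The usual second variation formula holds on Sasaki manifolds \cite{FOW,GZ}. It shows that the Hessian of this function in the direction $\zeta$ is
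\begin{equation}\label{eq:second}
c\int|\bar\partial\nabla^{1,0}\dot\varphi|^2-\int(\ddot\varphi-|\partial\dot\varphi|^2)\,S_v.
\end{equation}

In local transverse holomorphic coordinates $z^a$ on the fibers, a tangent vector $\dot v$ to $\mathcal{S}$ has the horizontal lift $\Upsilon=\dot v-\varphi^{\bar ba}\varphi_{\dot v\bar b}\,\partial_a$. Let $A_v(\dot v)=\bar\partial\Upsilon$ along the fiber. By $K$-invariance, $\varphi_s$ is the pullback of $\varphi$ under the holomorphic map $(y,s)\mapsto(e^{s\zeta}y,e^{s\zeta}v)$, where now $s\in\CC$. Taking $\dot v=\zeta v$ we get
\[ \bar\partial\nabla^{1,0}\dot\varphi=-2A_v(\zeta v),\qquad\ddot\varphi-|\partial\dot\varphi|^2=4\,\partial\bar\partial\varphi(\Upsilon,\bar\Upsilon)=O(|v|^2). \]
So the second term in \eqref{eq:second} is $O(|v|^3)$.

We claim that the $K$-invariant Hermitian form $\int|A_0(\dot v)|^2$ on the Zariski tangent space $T_0\mathcal{S}$ is positive definite. If $A_0(\dot v)=0$, then $\Upsilon$ gives an invariant holomorphic section of $T\CC^N/\CC\xi$ over $\Ca\setminus\{0\}$, whose normal component is the first order deformation $\dot v$. By \eqref{eq:H1} it lifts to a holomorphic section of $T\CC^N$, which we can average to make it commute with $\xi$. Its $j$-th component lies in $R_{d_j}$, so it is a linear function. Hence $\dot v$ is tangent to the orbit $\mathcal{G}[\Ca]$, and so $\dot v=0$.

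Extend this form to an invariant Hermitian product on $V$. The vector $v$ lies within $O(|v|^2)$ of $T_0\mathcal{S}$, and therefore so does $\zeta v$. After scaling the product, \eqref{eq:second} thus equals $2|\zeta v|^2+O(|v|^3)$. Since $2|\zeta v|^2$ is the Hessian of $\frac12|gv|^2$, the covariant derivative of $\mathfrak{m}-\mu$ on $K\backslash G$ is $O(|v|^3)$. Along the flow \eqref{eq:flow}, the inequality \eqref{eq:KN} shows that $|\gamma v|$ decays at a definite exponential rate with respect to arc length, and both $\mathfrak{m}$ and $\mu$ tend to zero. Integrating, we obtain $\mathfrak{m}(v)=\mu(v)+O(|v|^3)$. Since $\dot\varphi_0=2h_\zeta/r^2+O(|v|)$, comparison with \eqref{eq:Sv} gives
\[ \Scal(\ddb\psi|_{W_v})=-c\,r^{-4}h_{\mu(v)}+O(|v|^3). \]

Finally we remove this term. The element $\mu(v)$ is orthogonal to $\xi$, so $h=h_{\mu(v)}$ is harmonic, and
\[ \Delta^2(h\log r)=-8n(n+1)\,r^{-4}h. \]
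The linearization of the scalar curvature on $\Ca$ is a negative multiple of $\Delta^2$. Let $\rho=(2\psi(\cdot,0))^{1/2}$, and let $\mu(v)\psi$ denote the derivative of $\psi$ under the action of $\mu(v)$ on both variables. Then for a suitable constant $a>0$ the potential
\[ \Phi_v=\psi+a\,(\log\rho)\,\mu(v)\psi \]
satisfies (1) and (2). Multiplying the Hermitian product by $a$, we can assume that $a=1$. Property (3) then follows by Taylor expansion in $\mu(v)=O(|v|^2)$, using $\rho(e^\xi y)=e\rho(y)$.
\end{proof}

\section{Decay estimate}\label{sec:decay}

We first need a Liouville theorem for the linearized equation.

\begin{lemma}\label{lemma:liouville}
There is a $\beta>0$ with the following property. Let $\chi$ be a closed real $(1,1)$-form on $\Ca\setminus\{0\}$ with $\Delta\tr\chi=0$ and $|\chi|\leq Ce^{\beta|\log r|}$. Then $\chi=\ddb h_\zeta$ for some $\zeta\in\mathfrak{p}$.
\end{lemma}

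\begin{proof}
Homogeneous harmonic functions have degrees $d$ and $2-2n-d$, where $d$ lies in a discrete subset of $\{0\}\cup[1,\infty)$. We take $\beta<1$ so that no such degree other than $2$ lies in $[2-\beta,2+\beta]$. Then $\tr\chi$ is constant, and after subtracting a multiple of $\ddb r^2$ it is zero. So $\chi$ is harmonic, and its derivatives satisfy the corresponding scale invariant bounds. Shrinking a 2-cycle towards the vertex shows that $\chi$ is exact. By \eqref{eq:H1} we have $\chi=\ddb h$, and $h$ is harmonic.

By \eqref{eq:H1}, the operator $\ddb$ maps $C^\infty(\Ca\setminus\{0\})$ onto the Fr\'echet space of exact real $(1,1)$-forms. The open mapping theorem, together with scaling, gives for each $R>0$ a pluriharmonic function $p_R$ on $\Ca\setminus\{0\}$ such that
\[ \sup_{R\leq r\leq2R}|h-p_R|\leq CR^2e^{\beta|\log R|}. \]
Since $\pi_1(\Sigma)$ is finite, $p_R$ is the real part of a holomorphic function on $\Ca$, and so it is a sum of homogeneous pluriharmonic functions. Expand $h$ in eigenfunctions on $\Sigma$, and let $R$ tend to $0$ and to $\infty$. We find that $h$ is the sum of a pluriharmonic function and a harmonic function of degree two. The result follows from the description of such functions in Section~\ref{sec:model}.
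\end{proof}

Fix a null vector $v_0\in\mathcal{S}$. Let $X$ be a closed analytic subset of a neighborhood of $0\in\CC^N$, of pure dimension $n$ and containing $0$. Let $\omega$ be a K\"ahler-Einstein metric on its regular part, with Einstein constant in $[-1,1]$. We call elements $g\in G$ \emph{frames}. For an integer $k$ put
\[ y_{k,g}=ge^{k\xi}y,\qquad\omega_{k,g}=e^{-2k}\ddb\Phi_{gv_0}(y_{k,g}). \]
Write $v=gv_0$. We say that $(k,g)$ is \emph{$\delta$-close} if $e^{-2k}\leq\delta$, the set $y_{k,g}(X)$ is closed in $\{\rho<e^4\}$, and on this set each equation $P+v(P)$ of $W_v$ agrees with a holomorphic function on $\{\rho<e^4\}$ that is bounded by $\delta$. Here $P$ runs over a fixed basis of $\bigoplus_{d\leq D_1}I_d$.

If $\delta$ and $|v|$ are small, this implies that over $\{e^{-3}\leq\rho\leq e^3\}$ the set $y_{k,g}(X)$ is a smooth graph over $W_v$, of size $O(\delta)$ with all derivatives. Indeed its points there lie near $\Ca$, and locally $N-n$ of the perturbed equations cut out such a graph. As $X$ has pure dimension $n$, it contains either all of this piece of graph or none of it. The annulus is connected, and $X$ cannot avoid it, since otherwise it would have a compact component. We use these graphs to identify annuli in $X$ with annuli in $\Ca$.

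We define the excess
\[ E(k,g)=\sup_{e^{-1}\leq\rho(y_{k,g})\leq e}|\omega-\omega_{k,g}|_{\omega_{k,g}}, \]
which depends only on the coset $Kg$. On any fixed annulus, for $\zeta\in\mathfrak{p}$, we have
\begin{equation}\label{eq:change}
\begin{aligned}
e^{2k}(\omega_{k,e^\zeta g}-\omega_{k,g})&=\ddb h_\zeta+o(|\zeta|),\\
e^{2k}(\omega_{k+1,e^{-\mu(v)}g}-\omega_{k,g})&=O(|v|^4).
\end{aligned}
\end{equation}
The first formula holds as $|\zeta|,|v|,\delta\to0$, and the second is Proposition~\ref{prop:model}(3). For $\zeta\neq0$ the form $\ddb h_\zeta$ does not vanish on any open set. So there is an $\epsilon_1>0$ such that, if $\dist(g,g')\leq3\epsilon_1$ and $|v|,\delta$ are small, then
\begin{equation}\label{eq:frames}
\begin{aligned}
\dist(g',g)&\leq C\big(E(k,g)+E(k,g')\big),\\
\dist(g',e^{-\mu(v)}g)&\leq C\big(E(k,g)+E(k+1,g')+|v|^4\big).
\end{aligned}
\end{equation}

The following is the main estimate of the paper.

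\begin{prop}\label{prop:decay}
There is a constant $C$ such that the following holds for all sufficiently small $\epsilon$. Suppose that $g_a,\ldots,g_b$ are frames with
\[ \dist(g_k,g_{k+1})\leq\epsilon_1,\qquad E(k,g_k)\leq\epsilon,\qquad|g_kv_0|\leq\epsilon. \]
Suppose also that $(k,g)$ is $\delta_k$-close whenever $\dist(g,g_k)\leq1$, where $\sum\delta_k\leq\epsilon$. Then there are frames $\hat g_k$ with $\dist(\hat g_k,g_k)\leq C\epsilon$ such that, writing $v_k=\hat g_kv_0$ for $a\leq k\leq b$ and
\[ w_k=|v_k|^3+\sum_je^{-\beta|j-k|}\delta_j+\epsilon e^{-\beta(k-a)}+\epsilon e^{-\beta(b-k)}, \]
we have:
\begin{enumerate}
\item $E(k,\hat g_k)\leq Cw_k$ and $\dist(\hat g_{k+1},e^{-\mu(v_k)}\hat g_k)\leq Cw_k$.
\item $\sum w_k\leq C\epsilon$.
\item $\dist(g_k,\gamma(k))\leq C\epsilon$, where $\gamma$ solves \eqref{eq:flow} for $v_0$ with $\gamma(a)=g_a$.
\end{enumerate}
\end{prop}

\begin{proof}
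Let $\hat g_k$ minimize $E(k,\cdot)$ on the closed $\epsilon_1$-ball about $g_k$, and let $E_k\leq\epsilon$ be the minimum. By \eqref{eq:frames} both $\dist(\hat g_k,g_k)$ and $\dist(\hat g_k,\hat g_{k+1})$ are at most $C\epsilon$. In particular the minimum is interior, and $w_{k\pm1}\leq e^\beta w_k$ when $\epsilon$ is small. By \eqref{eq:frames}, statement (1) follows once we show that $E_k\leq Cw_k$.

Suppose that this fails. Then there is a sequence of examples with $\epsilon\to0$ and $\max_kE_k/w_k\to\infty$. In each example let $k$ attain the maximum. Since $E_k\leq\epsilon$, both $k-a$ and $b-k$ tend to infinity. Moreover
\[ E_{k+j}\leq e^{\beta|j|}E_k,\qquad|v_{k+j}|^3+\delta_{k+j}=o(E_k) \]
for each fixed $j\in\mathbf{Z}$. In the coordinates $y_{k,\hat g_k}$, larger and larger annuli in $X$ are graphs over $W_{v_k}$, of size $o(E_k)$ on compact sets, and they converge to $\Ca\setminus\{0\}$. Consider
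\[ \chi=E_k^{-1}e^{2k}(\omega-\omega_{k,\hat g_k}). \]
By \eqref{eq:frames} and \eqref{eq:change}, consecutive models $\omega_{k+i,\hat g_{k+i}}$ and $\omega_{k+i+1,\hat g_{k+i+1}}$ contribute to $\chi$ a difference $\ddb h_{\zeta_i}+o(1)$, with $|\zeta_i|\leq Ce^{\beta|i|}$. The forms $\ddb h_\zeta$ have scale invariant norm. Summing over $i$, we get $\limsup|\chi|\leq Ce^{\beta|\log r|}$, locally uniformly.

On compact sets the K\"ahler-Einstein metrics $e^{2k}\omega$ converge uniformly to the cone metric, and hence also smoothly, by the Evans-Krylov estimate. Their scalar curvature is $O(\delta_k)$. That of $e^{2k}\omega_{k,\hat g_k}$ is $o(E_k)$, by Proposition~\ref{prop:model}(2). Locally $\chi=\ddb f$ with $f$ bounded. The difference of the two scalar curvatures shows that $f$ satisfies a linear fourth order elliptic equation, whose coefficients converge smoothly to those of $\Delta^2$ and whose right hand side tends to zero. So a subsequence of the $\chi$ converges smoothly to a form as in Lemma~\ref{lemma:liouville}, and the limit is $\ddb h_\zeta$ for some $\zeta$. By \eqref{eq:change} the frame $e^{E_k\zeta}\hat g_k$ then has excess $o(E_k)$. This contradicts the choice of $\hat g_k$, and proves (1).

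From (1) and \eqref{eq:KN} we obtain
\[ |v_{k+1}|\leq|v_k|-c|v_k|^3+C|v_k|w_k. \]
We have $|v_k|\leq C\epsilon$, and the terms in $w_k$ other than $|v_k|^3$ have sum at most $C\epsilon$. Summing over $k$ therefore gives $\sum|v_k|^3\leq C\epsilon$, which is (2). The time one map of \eqref{eq:flow} does not increase distances, and it sends $\hat g_k$ to within $O(|v_k|^4)$ of $e^{-\mu(v_k)}\hat g_k$. So (3) follows from (1) and (2).
\end{proof}

\section{K-semistable singularities}\label{sec:semistable}

Let $(Z,p)$ be as in Theorem~\ref{thm:main}. Write $d_{KE}(f)$ for the order of vanishing of $f\in\mathcal{O}_{Z,p}$ with respect to $\omega$. By \cite{LX} this is the valuation minimizing the normalized volume. We first make the algebraic choices. Using Lemma~\ref{lemma:slice}, we identify $W$ with $W_{v_0}$ for a null vector $v_0\in\mathcal{S}$. We lift the coordinate functions of $W_{v_0}$ to $y_j\in\mathcal{O}_{Z,p}$. They embed the germ, its weighted tangent cone is $W_{v_0}$, and $d_{KE}$ is the filtration by the weights $d_j$.

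Apply Section~\ref{sec:flow} to $(G,V,v_0)$. After a linear change of coordinates commuting with $\xi$, the elements $\eta_\nu$ are diagonal, say $\eta_\nu=\operatorname{diag}(a_{1\nu},\ldots,a_{N\nu})$. This defines the functions $\lambda_j$, and
\[ \operatorname{diag}\big(1/\lambda_j(r)\big)=\Lambda(|\log r|)\,r^{-\xi}. \]
None of these choices involves $\omega$. By Lemma~\ref{lemma:slice} we have $W\cong\Ca$ exactly when $v_0=0$, that is, when $q=0$.

We use the two step degeneration theorem in the following form (see \cite[Section 3]{DS17} and \cite[Section 3]{Zh}). There are $h_k\in\mathcal{G}$ such that $h_k[W]\to[\Ca]$, the elements $h_{k+1}h_k^{-1}$ approach $K$, and the maps $h_ke^{k\xi}y$ on $(Z,e^{2k}\omega,p)$ converge to the embedding of the tangent cone. It is stated there for one particular choice of $y$. Any other choice differs from it by an element of $\mathcal{G}$ and by terms of higher weight. These terms contribute $O(e^{-ck})$, because $|h_k^{\pm1}|\leq e^{o(k)}$, so the statement holds for our $y$ too.

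\begin{proof}[Proof of Theorem~\ref{thm:main}]
We multiply the $h_k$ by elements converging to the identity, to get $g_k\in\mathcal{G}$ with $g_kv_0\in\mathcal{S}$ and $g_kv_0\to0$. By Lemma~\ref{lemma:slice}, $g_k\in G$ for large $k$. On $Z$ each equation of $W$ equals a sum of terms of higher weight. Since $|g_k^{\pm1}|\leq e^{o(k)}$, it follows that $(k,g)$ is $e^{-ck}$-close whenever $\dist(g,g_k)\leq1$ and $k$ is large. Smooth convergence to the tangent cone away from the vertex gives $E(k,g_k)\to0$, and we also have $\dist(g_k,g_{k+1})\to0$.

So Proposition~\ref{prop:decay} applies with a fixed large $a$ and every $b$. It shows that $\dist(g_k,\gamma(k))$ is bounded. By Proposition~\ref{prop:flow} the sequence
\begin{equation}\label{eq:bounded}
g_k\Lambda(k)^{-1}\quad\text{stays in a compact subset of }G.
\end{equation}
This gives (1), with $b_r=g_k\Lambda(|\log r|)^{-1}$ and $k=\lfloor|\log r|\rfloor$.

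For (2), let $\mathcal{B}$ be a set of monomials forming a basis of $R(\Ca)$. Since $\Lambda(\tau)$ is diagonal and $\Lambda(\tau)[W]\to[\Ca]$, it is also a basis of the coordinate ring of $W$. If $d_{KE}(f)=d$, then $f=P(y)+f'$, where $P$ is a non-zero combination of the monomials of weight $d$ in $\mathcal{B}$, and $f'$ has higher weight. For a monomial write $\lambda_\alpha=\prod\lambda_j^{\alpha_j}$. Among the monomials $y^\alpha$ in $P$, let $\lambda(r)$ be the largest of the functions $\lambda_\alpha(r)$, and let $P_0$ be the part of $P$ that attains it. Then
\[ f/\lambda(r)=P_0\big(y_1/\lambda_1(r),\ldots,y_N/\lambda_N(r)\big)+o(1)\quad\text{on }B(p,r). \]
By (1), every limit of the map $(y_j/\lambda_j(r))$ is an isomorphism onto $\Ca$, and $P_0\neq0$ in $R(\Ca)$. Hence $\sup_{B(p,r)}|f|\asymp\lambda(r)$. The same formula shows that $f\mapsto P_0$ is multiplicative. So the exponents of $\lambda$ define a valuation with graded ring $R(\Ca)$. They were computed without using $\omega$, so the valuation depends only on the germ.
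\end{proof}

Letting $b\to\infty$ in Proposition~\ref{prop:decay} we also get $w_k\leq Ck^{-3/2}$. So at distance $r$ from $p$ the metric agrees with a model metric up to $O(|\log r|^{-3/2})$, and this model differs from the cone by $O(|\log r|^{-1/2})$.

\section{Minimal bubbles}\label{sec:bubble}

We now take $(\mathcal{X},\sigma)$ as in Theorem~\ref{thm:main2}, and apply the previous section to $(X_0,p)$. We use two facts about a rescaled limit $(Z',z')$. It is a normal affine variety, whose coordinate ring consists of the holomorphic functions of polynomial growth \cite{DS17}. The order of vanishing at $z'$ is the valuation minimizing the normalized volume, and the minimum is $n^n$ times the volume density at $z'$ \cite{LX}.

We begin with the construction of $Y$ and $\varrho$. Lift the $y_j$ to functions on $\mathcal{X}$ that vanish along $\sigma$. Then $(y,t)$ embeds the germ of $\mathcal{X}$. Let $P$ run over a basis of $\bigoplus_{d\leq D_1}I_d$ consisting of joint eigenvectors of $\xi$ and the $\eta_\nu$. We write $\deg$ for the $\xi$-weight, and $\lambda_P$ for the common value of $\lambda_\alpha$ over the monomials in $P$. By Nakayama's lemma, on $\mathcal{X}$ we have equations
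\begin{equation}\label{eq:equations}
P(y)=\sum_{y^\alpha\in\mathcal{B},\ \deg y^\alpha\leq\deg P}c_{P,\alpha}(t)\,y^\alpha+(\text{terms of weight}>\deg P),
\end{equation}
with $c_{P,\alpha}$ holomorphic. At $t=0$ the terms of weight $\deg P$ give the equations of $W$, and the terms of lower weight vanish.

Consider a non-zero term of lower weight, with $c_{P,\alpha}=\bar c_{P,\alpha}t^e+O(t^{e+1})$ and $\bar c_{P,\alpha}\neq0$. The relation $|t|^e\lambda_\alpha(r)\asymp\lambda_P(r)$ has a unique solution of the form
\[ r=|t|^s\prod_\nu\ell_\nu(|t|)^{\kappa_\nu},\qquad\text{and }s=\frac{e}{\deg P-\deg y^\alpha}. \]
Let $\varrho(t)$ be the largest of these finitely many functions, and call the terms that give it \emph{dominant}. If there are no terms of lower weight, set $\varrho=0$ and $s=\infty$. Define
\[ Y=\Big\{P(y)=\sum_{\text{dominant}}\bar c_{P,\alpha}\,y^\alpha\ \text{ for all }P\Big\}\subset\CC^N. \]
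Both $\varrho$ and $Y$ depend on the lifts $y_j$, which we will improve below.

\begin{prop}\label{prop:bubble}
Suppose that $t_i,r_i\to0$ and $r_i\geq\max(\varrho(t_i),|t_i|^S)$ for some fixed $S$. Along a subsequence the limit $(Z',z')$ in \eqref{eq:bubble} is asymptotic to $\Ca$, and the maps $(y_j/\lambda_j(r_i))$ converge to an embedding of $Z'$ that takes $z'$ to $0$. If $\varrho(t_i)/r_i\to0$, then the image is $\Ca$ and $Z'$ is a cone with vertex $z'$. If $r_i=\varrho(t_i)$, then the image is $Y$, up to a diagonal automorphism of $\Ca$.
\end{prop}

\begin{proof}
Let $g_k^0$ be the frames for $X_0$, which satisfy \eqref{eq:bounded}. Suppose that $k$ is large, $e^{-k}\geq r_i$, and $\dist(g,g_k^0)\leq2$. Then $|gv_0|\leq Ck^{-1/2}$. Dividing \eqref{eq:equations} by $\lambda_P(e^{-k})$ shows that $(k,g)$ is $\delta_k$-close for $X_{t_i}$, where
\[ \delta_k=C\big(e^{-ck}+(r_ie^k)^c\big). \]
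The first summand bounds the terms of higher weight. It also bounds the differences $c_{P,\alpha}(t_i)-c_{P,\alpha}(0)$ in weight $\deg P$, since $|t_i|\leq e^{-k/S}$. The second bounds the terms of lower weight, because they are bounded at the scale $r_i$, and $\ell_\nu(r')/\ell_\nu(r)\leq1+\log(r/r')$ for small $r'<r$.

Fix a small $\epsilon$. Choose $a$ and $T$ large, and put $B_i=\lfloor|\log r_i|\rfloor-T$. We can arrange that $|gv_0|\leq\epsilon$ for the frames above when $k\geq a$, and that $\sum_{k=a}^{B_i}\delta_k\leq\epsilon$. We can also arrange that the $g_k^0$ with $k\geq a$ satisfy the hypotheses of Proposition~\ref{prop:decay} on $X_0$, with excess at most $\epsilon/2$. Let $b_i\leq B_i$ be maximal such that there are frames $g_a=g_a^0,g_{a+1},\ldots,g_{b_i}$ for $X_{t_i}$ with
\begin{equation}\label{eq:chain}
\dist(g_k,g_k^0)\leq1,\qquad\dist(g_k,g_{k+1})\leq\epsilon_1,\qquad E(k,g_k)\leq\epsilon.
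\end{equation}
Since $\omega_t\to\omega_0$ smoothly on the regular set, $b_i\to\infty$. Applying Proposition~\ref{prop:decay} on both $X_{t_i}$ and $X_0$, we get
\begin{equation}\label{eq:better}
\dist(g_k,g_k^0)\leq C\epsilon,\qquad\limsup_{i\to\infty}w_{b_i-j}\leq Ce^{-cj}\quad(j\geq0).
\end{equation}

We pass to the limit at the scale $e^{-b_i}$, in the coordinates $y^{(i)}=\Lambda(b_i)e^{b_i\xi}y$. Along a subsequence the normalized equations \eqref{eq:equations} converge to equations $P=(\text{terms of lower weight})$, which define a scheme $Y'$. For each fixed $j$ the frames $\hat g_{b_i-j}\Lambda(b_i)^{-1}$ converge along a subsequence. By Proposition~\ref{prop:decay} and \eqref{eq:better}, their limits converge in $K\backslash G$ as $j\to\infty$, to a frame $g$ within $C\epsilon$ of the first of them. The annuli with $k\leq b_i$ converge smoothly to an end contained in $Y'$. On this end the limit metric is asymptotic, at a polynomial rate, to the pullback of the cone metric by $g$.

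The region of $X_{t_i}$ enclosed by the last annulus has bounded diameter at this scale. Otherwise the pointed limit based on that annulus would have two ends. By the splitting theorem \cite{CC} it would have linear volume growth, which is impossible as one of its ends is conical. We can therefore take $\sigma(t_i)$ as the base point. The limit $(Z',z')$ is asymptotic to $\Ca$, and the $y^{(i)}$ converge to a holomorphic map $Z'\to Y'$. This map takes $z'$ to $0$, and is an isomorphism outside compact sets.

The ideal of top weight parts of the ideal of $Y'$ contains the prime ideal $I$, and $\dim Y'\geq n$. So the two ideals agree, and $Y'$ degenerates flatly to $\Ca$. In particular $Y'$ is a normal variety. Both $Z'$ and $Y'$ are normal Stein spaces, so by Hartogs' theorem $Z'\to Y'$ is an isomorphism.

Suppose that $Y'=\Ca$. Then the volume density of $Z'$ at $z'$ is that of $\Ca$, which is also its density at infinity. So $Z'$ is a cone with vertex $z'$. This use of the volume density is borrowed from Sun-Zhang~\cite{SZ}. The function $y_j$ vanishes to order $d_j$ at $z'$, by the uniqueness of the minimizing valuation, and it has growth rate $d_j$ at infinity. It is therefore homogeneous of degree $d_j$ on $Z'$. So the limit metric is homogeneous with respect to $\xi$, and it must equal the cone metric to which it is asymptotic. Consequently
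\[ E\big(b_i+1,g\Lambda(b_i)\big)\to0. \]
The frame $g\Lambda(b_i)$ is within $C\epsilon$ of $g_{b_i}$, and by \eqref{eq:better} also of $g^0_{b_i+1}$. If $b_i<B_i$ we could append it to the chain \eqref{eq:chain}, contradicting maximality.

If $B_i-b_i\to\infty$ along a subsequence, then the terms of lower weight tend to zero and $Y'=\Ca$. We have just seen that this is impossible. Hence $B_i-b_i$ is bounded, and the scales $e^{-b_i}$ and $r_i$ are comparable. It remains to identify the limit equations at the scale $r_i$. If $\varrho(t_i)/r_i\to0$ they define $\Ca$. If $r_i=\varrho(t_i)$, we replace $\lambda_j(\varrho)$ by
\begin{equation}\label{eq:normalization}
t^{sd_j}\prod_\nu\ell_\nu(|t|)^{a_{j\nu}+\kappa_\nu d_j},
\end{equation}
using a branch of $\log t$. In the limit this changes the coordinates by an element of the torus generated by $\xi$ and $\eta_1$, and the equations become those of $Y$.
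\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We first show that $s$ is bounded, independently of the lifts $y_j$. Since $\Ca$ has a smooth cross section and is not $\CC^n$, Obata's theorem gives $d_{\min}=\min d_j>1$. Let $S<s$. Proposition~\ref{prop:bubble} at the scale $|t|^S$, together with the gradient estimate, shows that
\[ |dy_j|_{\omega_t}(\sigma(t))\leq|t|^{S(d_{\min}-1)-o(1)}. \]
For a lower bound, let $\Omega$ generate $mK_{\mathcal{X}/\Delta}$ near $p$, and write $\omega_t^n=e^{F_t}|\Omega|^{2/m}$. The sum of $F_t$ and a multiple of a local potential is pluriharmonic. So $F_t$ is uniformly bounded near $p$, by the maximum principle and smooth convergence away from $p$. Let $e_0$ be the least order of vanishing along $\sigma$ of the functions $(dy_{j_1}\wedge\cdots\wedge dy_{j_n})^m/\Omega$. It is finite because $\sigma(t)$ is a smooth point for $t\neq0$. It does not depend on the lifts, since the $dy_j$ generate the relative cotangent sheaf. Comparing the two estimates gives $mnS(d_{\min}-1)\leq e_0$. In particular $\varrho\neq0$.

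Next we improve the lifts. Suppose that $(Y,0)$ has the same normalized volume as $\Ca$. Then the limit $Z'\cong Y$ at the scale $\varrho$ is a cone with vertex $0$, so its coordinate ring is graded. The piece of degree $d$ consists of the polynomials in $y$ of weight at most $d$ on which the minimizing valuation at $0$ is at least $d$. The top homogeneous part of $y_j$ has the form $y_j-Q_j(y)$, where $Q_j$ has weight less than $d_j$ and no constant term. These top parts satisfy the equations of $\Ca$.

By the definition of the dominant terms, $Y$ is invariant under $e^{2\pi\sqrt{-1}s\xi}$ and under the groups generated by the $\eta_\nu+\kappa_\nu\xi$. They preserve the grading, by its description above. So we can take $Q_j=\sum q_{j\alpha}y^\alpha$ to have the same eigenvalues as $y_j$. In particular $e_{j\alpha}=s(d_j-\deg y^\alpha)$ is a positive integer whenever $q_{j\alpha}\neq0$. Define new lifts
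\[ y_j'=y_j-\sum_\alpha q_{j\alpha}\,t^{e_{j\alpha}}y^\alpha. \]
At the scale $\varrho$, with the normalization \eqref{eq:normalization}, they converge to $y_j-Q_j(y)$, so their limit image is $\Ca$. At any scale $r\to0$ with $\varrho/r\to0$ they differ from the $y_j$ by $o(1)$ after normalization, so again the image is $\Ca$. On the other hand, at their own scale $\varrho'$ the image is not $\Ca$, because the monomials in $\mathcal{B}$ are independent on $\Ca$. Hence $\varrho'/\varrho\to0$.

The exponents $(s,\kappa_1,\ldots,\kappa_q)$ are determined by an integer $e\geq1$ and one of finitely many pairs $(P,\alpha)$. Since $s$ is bounded, there are only finitely many possibilities, and the improvement stops after finitely many steps. We let $Y$ and $\varrho$ be those of the final lifts. Their construction uses only the germ of $(\mathcal{X},\sigma)$.

By Proposition~\ref{prop:bubble}, every limit at a scale $r_i\asymp\varrho(t_i)$ is asymptotic to $\Ca$ and biholomorphic to $(Y,0)$. Its density at the base point differs from that of $\Ca$, and so is larger. It is therefore a minimal bubble. If $r_i/\varrho(t_i)\to\infty$ along a subsequence, then the limit is a cone with vertex at the base point. If $r_i/\varrho(t_i)\to0$ along a subsequence, then by the Bishop-Gromov inequality the density of the limit at infinity is at least the density of $(Y,0)$. In that case the limit is not asymptotic to $\Ca$. This completes the proof.
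\end{proof}

The construction has the two steps predicted in \cite{Sun}. If we rescale by $t^{-s\xi}$ alone, then \eqref{eq:equations} converges to a negative weight deformation of $W$, of the kind constructed in \cite{Od2}. The bubble $Y$ is the limit of this variety under $\prod_\nu\ell_\nu(|t|)^{-(\eta_\nu+\kappa_\nu\xi)}$.

\section{An example}\label{sec:example}

Consider the Fano fivefold
\[ M_0=\{x_0u_0^3+x_1u_1^3+x_2u_2^3+x_3u_3^3=0\}\subset\mathbf{P}^3\times\mathbf{P}^3, \]
which admits a K\"ahler-Einstein metric by Cable~\cite{Ca}. Let $M$ be obtained by adding $x_0u_0u_1^2+x_0u_1u_2u_3$ to the equation. Let $W$ and $\Ca$ be the cones over $M$ and $M_0$ for the anticanonical bundle $\mathcal{O}(3,1)$. Its sections have degree $6$. Limit spaces whose singularities are cones over strictly K-semistable Fano manifolds are constructed in \cite[Section 6]{Zh}. We compute the asymptotics of any limit $(Z,p)$ as in Theorem~\ref{thm:main} whose germ is that of $W$.

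The identity component of $G$ is generated by the scalings and by the torus that gives $u_i$ weight $a_i$ and $x_i$ weight $-3a_i$, where $\sum a_i=0$. By the $S_4$ symmetry, this torus is orthogonal to $\xi$, and our form on it is a multiple of $\sum a_i^2$. The two added monomials are non-trivial first order deformations, with weights
\[ \alpha_1=(-2,2,0,0),\qquad\alpha_2=(-3,1,1,1) \]
relative to the equation of $M_0$. The remaining components of $v_0$ have weights $i\alpha_1+j\alpha_2$ with $i,j\geq0$ and $i+j\geq2$, and they do not affect the algorithm.

In step (a) we minimize $|a|$ subject to $-a\cdot\alpha_1\geq\frac12$ and $-a\cdot\alpha_2\geq\frac12$. Since $\alpha_1\cdot\alpha_2=|\alpha_1|^2=8$, the solution is $\eta_1=\frac18(1,-1,0,0)$, and both constraints are equalities. In step (b) the closed orbit is that of the $\alpha_1$-component, and $v_1$ is the $\alpha_2$-component. We now minimize $|a|$ subject to $a\cdot\alpha_1=0$ and $-a\cdot\alpha_2\geq\frac12$. This gives $\eta_2=\frac18(1,1,-1,-1)$, and the algorithm stops with $q=2$. The function $x_0^3u_0$ has weight $-8a_0$, which is $-1$ for both $\eta_1$ and $\eta_2$. Therefore
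\[ \sup_{B(p,r)}|x_0^3u_0|\asymp\frac{r^6}{|\log r|\,\log|\log r|}. \]

\end{document}
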